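\documentclass[12pt]{article}
\usepackage{a4,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\finpf}{\hfill$\Box$\bigskip}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{N}}
\begin{document}

\begin{center}
{\large\bf CURVES OF GENUS 3 WITH A GIVEN NUMBER OF POINTS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

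\begin{abstract}
We show that, for $\epsilon>0$ and all sufficiently large odd $q$, every integer $N$ with $|N-q-1|\leq6\sqrt q-q^{1/4+\epsilon}$ is the number of points on a smooth plane quartic over $\F_q$.
\end{abstract}

\section{Introduction}

Let $C$ be a curve of genus $g$ over the finite field $\F_q$, and call the integer $a(C)=q+1-\#C(\F_q)$ its \emph{trace}. By Weil's theorem, the trace lies in the interval $[-2g\sqrt q,2g\sqrt q]$. The converse problem is to decide which integers in this interval are traces of curves of genus $g$. In particular, one asks whether the set of traces has any gaps away from the two ends. We will call this the gap problem.

M. Deuring and W. Waterhouse have determined the traces in genus $1$ (see \cite{Wat}). E. Howe, E. Nart and C. Ritzenthaler have determined the isogeny classes which contain the jacobian of a curve of genus $2$, and hence the traces in that genus (see \cite{HNR}). In any genus, the equidistribution theorem of N. Katz and P. Sarnak shows that the gaps have length $o(\sqrt q)$ (see \cite{KS}, and \cite{BHLR} for the consequences for the largest number of points), but it does not detect individual integers.

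In genus $3$ there is a difficulty, pointed out by J.-P. Serre. An indecomposable principally polarised abelian threefold over $\F_q$ is either a jacobian or the quadratic twist of one. So the construction of a threefold of trace $a$ shows only that one of $a,-a$ is the trace of a curve (see \cite{Ser}). This is why K. Lauter's theorem gives a curve within $3$ of either the upper or the lower Serre--Weil bound, without saying which (see \cite{Lau}). The sign has been computed by E. Howe, F. Lepr\'evost and B. Poonen for certain quotients of a product of three elliptic curves (see \cite{HLP}), and expressed by means of a Siegel modular form by G. Lachaud, C. Ritzenthaler and A. Zykin (see \cite{LRZ}). It has been controlled for particular traces over particular fields by T. Ibukiyama, by R. Auer and J. Top, and by J.-F. Mestre, among others (see \cite{Ibu,AT,Mes}). The traces of all plane quartics over small prime fields are tabulated in \cite{LRRS}. As far as we know, the gap problem in genus $3$ has remained open.

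We solve it for odd $q$. We show that, once $q$ is large, every integer at distance at least $q^{1/4+\epsilon}$ from the ends of $[-6\sqrt q,6\sqrt q]$ is the trace of a smooth plane quartic. We also show that only $O(q^{1/5+\epsilon})$ integers in the whole interval are not such traces (Theorem \ref{main}). We do not treat even $q$, and we do not determine the exceptions near the ends.

We give an explicit quartic attached to a curve $Y^2=UF(U)$ of genus $2$ and an elliptic curve $Y^2=U(U^2+MU+\rho)$. Its trace is the sum of their traces multiplied by a sign, and the sign is the quadratic character of the cubic resolvent of $F$ evaluated at $M$. Letting the elliptic curve move in its isogeny class, we deduce that the sign can be made positive for all but $O(q^{3/2})$ of the curves of genus $2$.

We give a lower bound for the number of curves of genus $2$ with a given trace and with three rational Weierstrass points. The Weierstrass points are made rational by choosing jacobians with real multiplication by a field in which $2$ splits. The bound exceeds $q^{3/2}$ in the range stated above, and the result follows.

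In what follows, $q$ is a power of an odd prime $p$, and $\chi$ is the quadratic character of $\F_q$, with $\chi(0)=0$. Curves are smooth, projective and geometrically irreducible, and are counted up to isomorphism over $\F_q$. The letter $\epsilon$ denotes an arbitrary positive number. Implied constants depend at most on $\epsilon$; they are not effective, since we use the Brauer--Siegel theorem.

\section{Ordinary Abelian Varieties over Finite Fields}\label{ord}

We will need many elliptic curves and many abelian surfaces with prescribed Frobenius. In this section, we collect the known results which produce them, and then deal with the elliptic curves.

Let $\pi$ be an algebraic integer such that $K=\Q(\pi)$ is a CM field and $\pi\bar\pi=q$. Suppose that the middle coefficient of the minimum polynomial of $\pi$ is prime to $p$. The following facts are due to P. Deligne and, as regards polarisations, to E. Howe (see \cite{Del}, and \cite{How}, \S4).
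\begin{itemize}
\item The abelian varieties over $\F_q$ whose Frobenius has this characteristic polynomial correspond, up to isomorphism, to the $\Z[\pi,\bar\pi]$-lattices $\fa$ in $K$, up to multiplication by $K^*$. We write $A_\fa$ for the variety corresponding to $\fa$.
\item $A_\fa[2]$ is isomorphic to $\fa/2\fa$, compatibly with endomorphisms, and Frobenius acts as $\pi$.
\item There is a CM type $\Phi$ of $K$ with the following property. The variety $A_\fa$ has a principal polarisation over $\F_q$ if there is an element $\xi$ of $K$ such that $\phi(\xi)$ is positive imaginary for all $\phi\in\Phi$, and the form $\Tr_{K/\Q}(\xi x\bar y)$ is integral and unimodular on $\fa$.
\end{itemize}

We write $h(\cO)$ for the order of the Picard group of an order $\cO$. The following estimate is standard:

\begin{lemma}\label{class}
Let $K$ be a CM field of degree $2$ or $4$, let $\fo$ be the ring of integers of its maximal real subfield $K_0$, and let $\cO$ be an order in $K$ containing $\fo$. Then
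\[\frac{h(\cO)}{h(\fo)}\gg\frac{|\disc\cO|^{1/2-\epsilon}}{(\disc\fo)^{1/2}}.\]
\end{lemma}

\pf We have $\cO=\fo+\ff\cO_K$ for an ideal $\ff$ of $\fo$, and $\disc\cO=(\Nm\ff)^2\disc\cO_K$. The index of $\fo^*$ in $\cO_K^*$ is at most $12$, and the regulator of $K$ is at most twice that of $K_0$ (see \cite{Was}, Theorem 4.12 and Proposition 4.16). So the class number formula for orders (see \cite{Neu}, Ch. I Theorem 12.12) gives
\[\frac{h(\cO)}{h(\cO_K)}=\frac{\#(\cO_K/\ff\cO_K)^*}{[\cO_K^*:\cO^*]\,\#(\fo/\ff)^*}\geq\frac{\Nm\ff}{12}\prod_{\fq\mid\ff}\left(1-\frac1{\Nm\fq}\right)\gg(\Nm\ff)^{1-\epsilon}.\]
For number fields of bounded degree, with discriminant of absolute value $d$, the product of the class number and the regulator is $\gg d^{1/2-\epsilon}$ and $\ll d^{1/2+\epsilon}$. This is the Brauer--Siegel theorem (see \cite{Lan}, Ch. XVI). Applying it to $K$ and to $K_0$ gives the lemma.
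\finpf

For $\rho\in\F_q^*$ and $M\in\F_q$ with $M^2\neq4\rho$, let $E_{M,\rho}$ be the elliptic curve
\[E_{M,\rho}\colon Y^2=U(U^2+MU+\rho).\]
We call an integer $t$ \emph{admissible} if
\[t\equiv q+1\pmod4,\qquad p\nmid t,\qquad|t|\leq2\sqrt q-1.\]

\begin{prop}\label{ell}
Suppose that $q$ exceeds a suitable absolute constant, and let $t$ be admissible. Then each of the two classes of $\F_q^*$ modulo squares contains an element $\rho$ such that $a(E_{M,\rho})=t$ for at least $q^{1/5}$ values of $M$.
\end{prop}

\pf Let $\pi$ be a zero of $X^2-tX+q$. The element $(\pi-1)/2$ has trace $(t-2)/2$ and norm $(q+1-t)/4$, so it is integral. The discriminants of the orders $\Z[\pi]$ and $\Z[(\pi-1)/2]$ are at least $\sqrt q/2$ in absolute value. By Lemma \ref{class}, the invertible ideals of each order give at least $2q^{1/5}$ elliptic curves of trace $t$.

For the first order, $\fa/2\fa$ is isomorphic to $\F_2[X]/(X-1)^2$ with $\pi$ acting as $X$, so there is exactly one rational point of order $2$. For the second order, $\pi$ acts trivially on $\fa/2\fa$, so there are three. Hence all these curves have equations $Y^2=U(U^2+bU+c)$, where $b^2-4c$ is a non-square for the first order and a square for the second.

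Fix one of the orders. Replacing $(b,c)$ by $(e^2b,e^4c)$ does not change the curve, and a class modulo squares is the union of at most two classes modulo fourth powers. So there is a $\rho$ in the relevant class such that at least $q^{1/5}$ of the curves have an equation with $b^2-4c=\rho$. These equations have distinct values of $b$, and the curve with coefficient $b$ is $2$-isogenous over $\F_q$ to $E_{-2b,\rho}$.
\finpf

\section{The Cubic Resolvent}\label{res}

Our control of Serre's sign comes from a formula for it in terms of a cubic polynomial. In this section, we prove the formula, and then show that the sign is rarely negative throughout an isogeny class of elliptic curves.

Let $F=\sum_{i=0}^4F_iU^i$ be a quartic over $\F_q$ with no multiple zeros, such that $\rho=F_0F_4$ is non-zero. Let $C_F$ be the curve of genus $2$
\[C_F\colon Y^2=UF(U),\]
and define the \emph{cubic resolvent} of $F$ to be the monic cubic
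\begin{equation}\label{resolvent}
R_F(M)=(M+F_2)(M^2-4\rho)+F_1F_3M+F_0F_3^2+F_4F_1^2.
\end{equation}
Let $M\in\F_q$ be such that $\Delta=M^2-4\rho$ and $R_F(M)$ are non-zero, and put
\begin{gather*}
k=\frac{R_F(M)}{\Delta^2},\qquad h_2=\frac{MF_1+2F_0F_3}{\Delta},\qquad h_0=\frac{MF_3+2F_4F_1}{\Delta},\\
h(x,z)=h_2x^2+2xz+h_0z^2,\qquad r(X,Z)=k(F_0X^2+MXZ+F_4Z^2).
\end{gather*}
We define $Q_{F,M}$ to be the plane quartic
\[Q_{F,M}\colon\left(y^2-h(x,z)\right)^2=4r(x^2,z^2).\]

\begin{prop}\label{glue}
$Q_{F,M}$ is smooth, and
\[a(Q_{F,M})=\chi(R_F(M))\left(a(E_{M,\rho})+a(C_F)\right).\]
\end{prop}

The geometry behind this proposition is known. W. Barth showed that bielliptic curves of genus $3$ move in pencils with a fixed Prym surface (see \cite{Bar}). C. Ritzenthaler and M. Romagny gave an explicit curve of genus $2$ whose jacobian is isogenous to this surface (see \cite{RR}), and J. Hanselman, S. Schiavone and J. Sijsling studied the inverse construction (see \cite{HSS}). We need the exact sign, so we count points directly.

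For example, take $q=5$, $F=U^4+3U^3+2U^2+U+1$ and $M=1$. Then $R_F(M)=4$, $a(E_{M,\rho})=-2$ and $a(C_F)=3$. The quartic is $(y^2-x^2-2xz)^2=4(x^4+x^2z^2+z^4)$, which has five points, as predicted.
\bigskip

\pf {\bf(of Proposition \ref{glue})} For $u\neq0$, put $A=u-h_2$ and $B=u^{-1}-h_0$, and consider the binary quadratic form
\[G_u(X,Z)=(AX+BZ)^2-4r(X,Z).\]
It is never the zero form, since $r$ has non-zero discriminant.

The first step is to show that
\begin{equation}\label{disc}
\disc G_u=16ku^{-2}F(u).
\end{equation}
Expanding gives $\disc G_u=16k(F_4A^2-MAB+F_0B^2+k\Delta)$. The expression in brackets is
\begin{multline*}
F_4u^2+(Mh_0-2F_4h_2)u+(F_4h_2^2-Mh_0h_2+F_0h_0^2-M+k\Delta)\\
+(Mh_2-2F_0h_0)u^{-1}+F_0u^{-2}.
\end{multline*}
By the definitions of $h_0$ and $h_2$, the coefficients of $u$ and $u^{-1}$ are $F_3$ and $F_1$. So the constant term is
\[-\frac{F_3h_2+F_1h_0}{2}-M+k\Delta=\frac{R_F(M)-F_1F_3M-F_0F_3^2-F_4F_1^2}{\Delta}-M=F_2,\]
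which proves (\ref{disc}).

The second step is to show that $Q_{F,M}$ is smooth. There is no point on it with $x=z=0$, and a singular point satisfies $y(y^2-h)=0$. If $y^2=h$, then $(x:z)$ is a multiple zero of $r(x^2,z^2)$, which is impossible since $k\rho\Delta\neq0$. If $y=0$, then $(x:z)$ is a multiple zero of $h(x,z)^2-4r(x^2,z^2)$. The coefficients of $x^4$ and $x^3z$ in this form are $h_2^2-4kF_0$ and $4h_2$, and these are not both zero. So $z\neq0$, and similarly $x\neq0$. Write the multiple zero as $(x_0:1)$, and put $u_0=-1/x_0$. From the identity
\[G_u(x^2,1)=\left(\frac{(xu+1)^2}{u}-h(x,1)\right)^2-4r(x^2,1),\]
the function $G_u(x^2,1)$ of $(x,u)$ vanishes at $(x_0,u_0)$ together with both its partial derivatives. Since $x_0\neq0$, the same is true of the function $G_u(X,1)$ at $(x_0^2,u_0)$. Now, for every $X$,
\[\disc G_u=\left(\frac{\partial G_u(X,1)}{\partial X}\right)^2-4G_u(1,0)G_u(X,1).\]
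Taking $X=x_0^2$ shows that $\disc G_u$ has a multiple zero at $u_0$. By (\ref{disc}), this contradicts the hypothesis on $F$.

The third step is to separate off the elliptic curve. Writing $y^2=h+2w$, we obtain
\begin{equation}\label{count}
\#Q_{F,M}(\F_q)=q+1+\sum_{(x:z)}\chi(r(x^2,z^2))+S,
\end{equation}
where
\[S=\sum_{(x:z)}\ \sum_{w^2=r(x^2,z^2)}\chi(h(x,z)+2w)\]
and $(x:z)$ runs over $\PP^1(\F_q)$. Since $\sum_X\chi(F_0X^2+MX+F_4)=-\chi(F_0)$, we have
\begin{align*}
\chi(k)\sum_{(x:z)}\chi(r(x^2,z^2))&=\chi(F_0)+\sum_{X\in\F_q}(1+\chi(X))\chi(F_0X^2+MX+F_4)\\
&=\sum_{X\in\F_q}\chi\left(X(F_0X^2+MX+F_4)\right).
\end{align*}
The substitution $U=F_0X$ shows that this equals $-a(E_{M,\rho})$.

The last step is to evaluate $S$. We claim that, for each $(X:Z)\in\PP^1(\F_q)$, the points $(x:z)$ with $(x^2:z^2)=(X:Z)$ contribute
\begin{equation}\label{fibre}
\sum_{u\in\F_q^*,\ G_u(X,Z)=0}\chi(u)
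\end{equation}
to $S$. The equation $G_u(X,Z)=0$ says that
\begin{equation}\label{ueq}
Xu+Zu^{-1}=L,\qquad\text{where }L=h_2X+h_0Z+2w,
\end{equation}
for a unique $w\in\F_q$ with $w^2=r(X,Z)$. So we may compare the two sides for one value of $w$ at a time. There are three cases.
\begin{itemize}
\item Suppose that $XZ$ is a non-square. There are no points $(x:z)$. The map $u\mapsto Z/(Xu)$ permutes the solutions of (\ref{ueq}) and changes the sign of $\chi(u)$, so both sides are zero.
\item Suppose that $XZ=0$, and take $(X,Z)$ to be $(1,0)$ or $(0,1)$. There is one point $(x:z)$, and both sides are $\chi(L)$.
\item Suppose that $XZ$ is a non-zero square, and take $(X,Z)=(x^2,z^2)$. The points $(\pm x:z)$ contribute $\chi(L+2xz)+\chi(L-2xz)$. Equation (\ref{ueq}) has $1+\chi(L^2-4x^2z^2)$ solutions, and each satisfies $u(L\pm2xz)=(xu\pm z)^2$. If there are none, then the two characters cancel. If there is one, then one of the characters is zero and the other is $\chi(u)$. If there are two, then both characters equal $\chi(u)$ for each solution $u$.
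\end{itemize}
This proves the claim. Summing (\ref{fibre}) over $(X:Z)$ and using (\ref{disc}), we find that
\[S=\sum_{u\in\F_q^*}\chi(u)\left(1+\chi(\disc G_u)\right)=\chi(k)\sum_{u\in\F_q}\chi(uF(u))=-\chi(k)\,a(C_F).\]
Since $\chi(k)=\chi(R_F(M))$, the proposition follows from (\ref{count}).
\finpf

To exploit the formula we take a high moment, in the manner of H. Davenport and P. Erd\H os (see \cite{DE}).

\begin{lemma}\label{moment}
Let $\cM$ be a subset of $\F_q$ with $n\geq\max(6,q^{1/5})$ elements. Then there are $O(q^{3/2})$ monic cubics over $\F_q$ which take no non-zero square value on $\cM$.
\end{lemma}

\pf Let $b$ be the number of such cubics. Each of them has at most three zeros, and so satisfies $\sum_{M\in\cM}\chi(R(M))\leq-n/2$. Therefore
\[b\left(\frac n2\right)^{16}\leq\sum_R\left(\sum_{M\in\cM}\chi(R(M))\right)^{16}=\sum_{M_1,\dots,M_{16}\in\cM}\ \sum_R\chi\left(\prod_{i=1}^{16}R(M_i)\right),\]
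where $R$ runs over all monic cubics. There are $O(n^8)$ tuples in which every value occurs an even number of times, and each contributes at most $q^3$.

For any other tuple, $P\mapsto\chi(\prod_iP(M_i))$ is a non-trivial Dirichlet character of $\F_q[X]$, to a modulus of degree at most $16$. Its $L$-function is a polynomial of degree at most $15$ whose inverse zeros have absolute value at most $\sqrt q$, by Weil's theorem (see \cite{Ros}, Chs. 4 and 9). The sum over $R$ is the coefficient of degree $3$ of this polynomial, so its absolute value is at most $\binom{15}{3}q^{3/2}$. Hence $b\ll q^3n^{-8}+q^{3/2}\ll q^{3/2}$.
\finpf

\begin{prop}\label{few}
Let $t$ be admissible. Then there are $O(q^{3/2})$ curves $C$ of genus $2$ over $\F_q$, with at least two rational Weierstrass points, such that $t+a(C)$ is not the trace of a smooth plane quartic over $\F_q$.
\end{prop}

\pf We may assume that $q$ is large. Let $\rho_1,\rho_2$ be the two elements given by Proposition \ref{ell}, and let $\cM_j$ be the set of those $M$ with $M^2\neq4\rho_j$ and $a(E_{M,\rho_j})=t$.

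Let $C$ be a curve as in the statement. Moving two rational Weierstrass points to $0$ and $\infty$, we can write $C=C_F$. For $c,e\in\F_q^*$, the substitution $F_i\mapsto e^2c^{i+1}F_i$ does not change $C$. When $e=c^{-1}$, it multiplies $F_0F_4$ by $c^2$, so we can arrange that $F_0F_4=\rho_j$ for some $j$. When $(c,e)=(d^2,d^{-3})$, it fixes $F_0F_4$ and multiplies $F_0$ by $d^{-4}$. So we can also arrange that $F_0$ lies in a fixed set of at most four elements.

By Proposition \ref{glue}, $R_F$ takes no non-zero square value on $\cM_j$. By Lemma \ref{moment}, there are therefore $O(q^{3/2})$ possibilities for $(j,F_0,R_F)$. By (\ref{resolvent}), these data determine $F_4$, $F_2$, $F_1F_3$ and $F_0F_3^2+F_4F_1^2$. So they determine the sum and the product of $F_0F_3^2$ and $F_4F_1^2$, which leaves at most eight possibilities for $F$.
\finpf

\section{Curves of Genus 2 with Given Trace}\label{two}

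In this section, we show that the curves to which Proposition \ref{few} applies are plentiful, even when the trace is prescribed and is close to $\pm4\sqrt q$. The precise statement is as follows:

\begin{theorem}\label{many}
There is an absolute constant $H_0$ with the following property. Let $H\geq H_0$, and let $s$ be an integer prime to $p$ such that $|s|\leq4\sqrt q-H$. Then the number of curves of genus $2$ over $\F_q$ with trace $s$ and with at least three rational Weierstrass points is $\gg q^{1/2-\epsilon}H^4$.
\end{theorem}

The idea of counting curves of genus $2$ by means of class numbers of orders in quartic CM fields is that used over prime fields by H. W. Lenstra, J. Pila and C. Pomerance (see \cite{LPP}). They were concerned with the order of the jacobian. Here the trace is fixed, and the Weierstrass points have to be rational whatever its residue modulo $4$ may be.
\bigskip

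\pf {\bf(of Theorem \ref{many})} Let $D$ be a prime such that
\begin{equation}\label{Drange}
D\equiv1\pmod{16},\qquad H/96\leq\sqrt D\leq H/48.
\end{equation}
If $H_0$ is large enough, then there are $\gg H^2/\log H$ such primes. Let $\fo$ be the ring of integers of $K_0=\Q(\sqrt D)$. We will construct $\gg q^{1/2-\epsilon}H^2$ suitable curves for which the Frobenius $\pi$ of the jacobian satisfies $\Q(\pi+\bar\pi)=K_0$. Different primes $D$ then give different curves, and the theorem follows since $H\leq4\sqrt q$.

The first step is to choose $\pi$. By (\ref{Drange}), $D$ has a square root in $\Z_2$ which is congruent to $1$ modulo $8$. So $2\fo=\fp\fp'$, where $\fp\neq\fp'$ and $\sqrt D\equiv1\pmod{\fp^3}$. There are three integers $m$ such that
\[1\leq m\leq24,\qquad s+m\equiv2(q+1)\pmod8.\]
They are distinct modulo $p$, and $p\nmid s$, so one of them satisfies $m^2D\not\equiv s^2\pmod p$. With this choice, put $\beta=(s+m\sqrt D)/2$. Then $\beta$ lies in $\fo$, its trace is $s$, its norm is prime to $p$, and
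\begin{equation}\label{cong}
\beta\equiv q+1\pmod{\fp^2}.
\end{equation}
Both conjugates of $\beta$ have absolute value at most $2\sqrt q-H/4$. So $4q-\beta^2$ is totally positive, and
\begin{equation}\label{size}
\Nm_{K_0/\Q}(4q-\beta^2)\geq qH^2/4.
\end{equation}
Let $\pi$ be a zero of $X^2-\beta X+q$. Then $K=\Q(\pi)$ is a quartic CM field with real subfield $K_0$, and the minimum polynomial of $\pi$ is
\[X^4-sX^3+(2q+\Nm_{K_0/\Q}\beta)X^2-qsX+q^2.\]
Its middle coefficient is prime to $p$, so the facts recalled in \S\ref{ord} apply.

The second step is to choose an order. The element $\theta=\pi-1$ has trace $\beta-2$ and norm $q+1-\beta$ over $K_0$. By (\ref{cong}), these lie in $\fp$ and $\fp^2$ respectively. It follows that
\[\cO=\fo+\fp^{-1}\theta\]
is an order, stable under complex conjugation and containing $\pi$ and $\bar\pi$. Its discriminant is $D^2\Nm_{K_0/\Q}(4q-\beta^2)/4$, which is $O(q^4)$. From Lemma \ref{class}, (\ref{Drange}) and (\ref{size}), we obtain
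\begin{equation}\label{hbound}
h(\cO)/h(\fo)\gg q^{1/2-\epsilon}H^2.
\end{equation}

The third step is to find principal polarisations. If $\fa$ is an invertible $\cO$-ideal, let $n(\fa)$ be the fractional $\fo$-ideal which is locally generated by $\alpha\bar\alpha$, where $\alpha$ is a local generator of $\fa$. The induced homomorphism from $\Pic\cO$ to $\Pic\fo$ is surjective. Indeed, it is the surjection from $\Pic\cO$ to $\Pic\cO_K$ followed by the norm, and the norm is surjective because $K/K_0$ is ramified at the infinite places (see \cite{Was}, Theorem 10.1). So there are $h(\cO)/h(\fo)$ classes of invertible ideals $\fa$ such that
\[\gamma\,n(\fa)=\fp\qquad\text{for some }\gamma\in K_0^*.\]
Given such $\fa$ and $\gamma$, put $\xi=\gamma/(\sqrt D(\pi-\bar\pi))$. Since $D$ is a prime congruent to $1$ modulo $4$, the ring $\fo$ has a unit of norm $-1$. Multiplying $\gamma$ by a unit, we can therefore make $\phi(\xi)$ positive imaginary for both $\phi\in\Phi$. Now
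\[\Tr_{K/\Q}(\xi x\bar y)=\Tr_{K_0/\Q}\left(\frac{\gamma\,\delta(x,y)}{\sqrt D}\right),\qquad\text{where }\delta(x,y)=\frac{x\bar y-\bar xy}{\pi-\bar\pi}.\]
The form $\delta$ is $K_0$-bilinear and alternating, and $\delta(\theta,1)=1$. So its values on $\cO$ generate $\fp^{-1}$, and its values on $\fa$ generate $n(\fa)\fp^{-1}$. As $\fa$ is projective of rank $2$ over $\fo$, this means that $\gamma\delta$ is a perfect $\fo$-valued pairing on $\fa$. Since $\sqrt D$ generates the different of $K_0$, the form $\Tr_{K/\Q}(\xi x\bar y)$ is integral and unimodular on $\fa$. Hence $A_\fa$ has a principal polarisation over $\F_q$.

A principally polarised abelian surface over $\F_q$ is the jacobian of a curve over $\F_q$, or a product of two elliptic curves over $\F_q$, or the restriction of scalars of an elliptic curve over $\F_{q^2}$ (a theorem of Weil; see \cite{HNR}, Theorem 1.3). In the second case the characteristic polynomial of Frobenius is reducible, and in the third case the trace is zero. Neither happens here. So $A_\fa$ is the jacobian of a curve $C$ of trace $s$, and different ideal classes give different curves.

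The last step is to show that $C$ has three rational Weierstrass points. We have
\[A_\fa[2]\cong\fa/\fp\fa\oplus\fa/\fp'\fa,\]
and each summand has order $4$. The Rosati involution is complex conjugation on $K$, so it fixes $\fo$. Hence the summands are orthogonal for the Weil pairing, which is therefore non-degenerate on each of them. Since $\pi-1$ lies in $\fp\cO$, Frobenius acts trivially on the first summand. So there are two rational points of order $2$ whose Weil pairing is $-1$.

The points of order $2$ correspond bijectively to the unordered pairs of Weierstrass points, and two of them have Weil pairing $-1$ exactly when the pairs have one element in common (see \cite{CF}, Ch. 3). So Frobenius preserves two pairs $\{W_1,W_2\}$ and $\{W_1,W_3\}$, and hence fixes each of $W_1,W_2,W_3$. Together with (\ref{hbound}), this completes the construction.
\finpf

\section{Curves of Genus 3 with Given Trace}\label{three}

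In this section, we compare the upper bound of \S\ref{res} with the lower bound of \S\ref{two}, and obtain our main result:

\begin{theorem}\label{main}
Let $q$ be an odd prime power, and call an integer \emph{missing} if it is not the trace of a smooth plane quartic over $\F_q$. Then, for every $H\geq1$, the number of missing integers $a$ with $|a|\leq6\sqrt q-H$ is
\[O\left(q^{1+\epsilon}H^{-4}\right).\]
In particular:
\begin{itemize}
\item[(i)] if $q$ is sufficiently large in terms of $\epsilon$, then every integer $N$ with
\[|N-q-1|\leq6\sqrt q-q^{1/4+\epsilon}\]
is the number of rational points on a smooth plane quartic over $\F_q$;
\item[(ii)] the interval $[-6\sqrt q,6\sqrt q]$ contains $O(q^{1/5+\epsilon})$ missing integers.
\end{itemize}
\end{theorem}

No congruence condition is imposed on the trace. This differs from genus $1$, where at most five multiples of $p$ are traces over a given field. Some restriction near the ends is necessary, since no curve of genus $3$ has trace $1-3\lfloor2\sqrt q\rfloor$ (see \cite{Ser}). We do not know whether the term $q^{1/4+\epsilon}$ in (i) can be replaced by a constant.
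\bigskip

\pf {\bf(of Theorem \ref{main})} We may assume that $H\leq6\sqrt q$. There are at most $12\sqrt q+1$ integers to consider, so the estimate is trivial when $H$ is bounded. We may therefore also assume that $H\geq\max(20,3H_0)$.

Let $a$ be a missing integer with $|a|\leq6\sqrt q-H$. Consider the interval
\[(2\sqrt q-13,\,2\sqrt q-1]\quad\text{if }a\geq0,\qquad[-2\sqrt q+1,\,-2\sqrt q+13)\quad\text{if }a<0.\]
It contains three integers congruent to $q+1$ modulo $4$, and they are distinct modulo $p$. So one of them, say $t$, is congruent to neither $0$ nor $a$ modulo $p$. Since $6\sqrt q\geq20$, we have $q\geq13$, so $|t|\leq2\sqrt q-1$ and $t$ is admissible. The integer $s=a-t$ is prime to $p$, and
\[|s|\leq\max(2\sqrt q,\,4\sqrt q-H+13)\leq4\sqrt q-H/3.\]
By Theorem \ref{many}, there are $\gg q^{1/2-\epsilon}H^4$ curves $C$ of genus $2$ with three rational Weierstrass points such that $t+a(C)=a$. Since $a$ is missing, all of them are among the curves counted in Proposition \ref{few}.

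At most six values of $t$ occur. For a fixed $t$, different values of $a$ give different curves. So, if $b$ is the number of missing integers with $|a|\leq6\sqrt q-H$, then Proposition \ref{few} gives
\[b\,q^{1/2-\epsilon}H^4\ll q^{3/2},\]
which is the stated estimate.

For (i), take $H=q^{1/4+\epsilon}$. Then $b=O(q^{-3\epsilon})$, so $b=0$ when $q$ is large. For (ii), take $H=q^{1/5}$. Then $b=O(q^{1/5+\epsilon})$, and at most $2H+2$ integers of the interval lie outside the range $|a|\leq6\sqrt q-H$.
\finpf

\end{document}
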